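\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\rmk}{\medskip\noindent{\bf Remark. }}
\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\mfc}{m_{\mathrm{fc},t}}
\newcommand{\rfc}{\rho_{\mathrm{fc},t}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

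\begin{document}
\title{\bf Convergence of Dyson Brownian motion in total variation\\ on mesoscopic scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
{\bf Abstract:} We study Dyson Brownian motion at any $\beta>0$, started from arbitrary deterministic data $V$. To an energy $E$ and a time $t$ we attach an explicit number $\K$, which is of order $Nt$ when $V$ is regular near $E$. We prove that the unfolded eigenvalues within $L$ mean spacings of $E$ are at total variation distance at most $C(L/\K)^{\min(1,2/\beta)-\eps}$ from the $\Sine$ process, with $C$ depending only on $\beta$ and $\eps$. The exponent $\min(1,2/\beta)$ is optimal, and when $\K\to\infty$ the distance tends to $0$ if and only if $L=o(\K)$. The proof couples the dynamics to a transported Gaussian ensemble, and uses a local maximum principle and Girsanov's theorem to make the two configurations coincide.
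\end{quote}

\section{Introduction}

The eigenvalues of an $N\times N$ matrix $W$ from the Gaussian Orthogonal Ensemble (GOE) fill the interval $[-2,2]$ according to the semicircle law. Near a bulk energy, after rescaling to unit density, they converge to a translation invariant point process. The same holds for the Gaussian $\beta$-ensemble at every $\beta>0$, and the limit is called $\Sine$ \cite{VV}. The Wigner--Dyson--Mehta conjecture predicts these limits for a much wider class of random matrices. The dynamical approach to it \cite{ESY} has three steps: a local law, the relaxation of Dyson Brownian motion (DBM) to local equilibrium, and a comparison argument. This paper is about the second step. For $\beta=1$ the question is when the spectrum of $V+\sqrt t\,W$, with $V$ deterministic, looks like that of the GOE.

Landon and Yau \cite{LY} answered this under a local regularity assumption. If the density of states of $V$ is bounded above and below on scales larger than $\eta_*$ in a window of width $G$, and $N^{\eps}\eta_*\le t\le N^{-\eps}G$, then the energy-averaged correlation functions and the law of finitely many gaps are asymptotically those of the GOE. Erd\H{o}s and Schnelli \cite{ES} obtained related results. Landon, Sosoe and Yau \cite{LSY} removed the energy average for $t\le N^{-\eps}G^2$, with an error $N^{-c}$ for a small $c>0$. For Wigner initial data, Bourgade \cite{Bo} showed that coupled gaps agree up to $N^{\eps}/(N^2t)$; see \cite{Zh} for an application to rates of convergence. For $\beta=2$, Claeys, Neuschel and Venker \cite{CNV} used determinantal formulas to reach times $(\log N)^{1+\eps}/N$ for data close to the quantiles of a fixed density. More recently, Bourgade and Huang \cite{BH} characterized $\Sine$ for rational $\beta$ by its loop equations, and this was extended to all $\beta$ in \cite{Loop}. It gives another route to convergence in distribution.

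Dyson's picture of local relaxation \cite{Dy} suggests more than these results provide. After time $t$, an entire window of width $o(t)$, which may contain almost $Nt$ particles, should be in equilibrium. This is known for smooth linear statistics \cite{DJ,LSY,HL}. We prove it for all observables at once, that is, in total variation. The result holds at a fixed energy, for every $\beta>0$, and with no assumption on $V$ or $t$. In the setting of \cite{LY} it gives the error $(L/Nt)^{1-\eps}$ for a window of $L$ particles. We also show that neither the range of $L$ nor the exponent can be improved.

The proof has four ingredients. First, on a long window the density is too far from constant for a rescaled GOE to serve as a reference. We construct instead a diffusion whose law at each time is exactly a Gaussian $\beta$-ensemble transported onto the density profile of the DBM. Time dependent reference measures were used in \cite{LSSY,ES}, and transport of $\beta$-ensembles in \cite{Sh,BFG}.

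Second, as in \cite{BEYY,LY}, we drive both systems by the same Brownian motions. Their difference is controlled on mesoscopic scales along characteristics, as in \cite{HL,Bo}, and then particle by particle through a maximum principle, an idea we take from \cite{BY,Bo}. Our maximum principle applies directly to the nonlinear equation and needs no level repulsion estimate.

Third, we add a small drift that forces the two configurations to coincide in the window, and we pay for it with Girsanov's theorem. Coupling by change of measure is a standard tool for Harnack inequalities \cite{ATW}. Here it has to be localized, and the maximum principle does this.

Finally, the two counting functions must be aligned modulo $1$. The role of the Gaussian mesoscopic shift in fixed energy universality was discovered in \cite{BEYY} and developed in \cite{LSY}. Modulo $1$ this shift is approximately a Brownian motion on the circle in logarithmic time. We attempt to couple it on each of a sequence of scales, and its mixing rate produces the exponent $2/\beta$.

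Section \ref{sec:results} contains the model and the main results, and Section \ref{sec:local} states the local law. The coupling is carried out in Section \ref{sec:dbm}. Section \ref{sec:lower} proves the lower bounds and Section \ref{sec:main} deduces the upper bounds. The local law is proved in Section \ref{sec:ll}.

\section{Main results}\label{sec:results}

\subsection{Definition of the model}

Fix $\beta>0$. For real numbers $V_1\le\dots\le V_N$, DBM is the ordered solution of
\begin{equation}\label{dbm}
\dd\lambda_i=\sqrt{\frac{2}{\beta N}}\,\dd B_i+\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j},\qquad \lambda_i(0)=V_i .
\end{equation}
By \cite{CL} there is a unique strong solution for every $\beta>0$ and every $V$, and each $|\lambda_i-\lambda_j|^{-1}$ is locally integrable in time. For $\beta=1$, $\lambda(t)$ is distributed as the spectrum of $\mathrm{diag}(V)+\sqrt t\,W$. For $V=0$ it is a Gaussian $\beta$-ensemble.

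\subsection{The deformed semicircle law and unfolding}

Let $m_V(z)=N^{-1}\sum_i(V_i-z)^{-1}$. The equation $\mfc(z)=m_V(z+t\mfc(z))$ has a unique solution in the upper half plane. It extends continuously to $\rr$ and is the Stieltjes transform of a probability density $\rfc$ \cite{Bi}.

\begin{defn}
Let $t>0$ and let $E$ satisfy $\rho:=\rfc(E)>0$. We set
\[
\K:=Nt\rho^2\,\bigl|1-t\,m_V'(E+t\mfc(E))\bigr|,\qquad
F(x):=N\int_E^x\rfc,\qquad \X:=\sum_i\delta_{F(\lambda_i(t))}.
\]
\end{defn}

Under the assumptions of \cite{LY} we have $\K\asymp Nt$, by the stability estimates in Section 7.1 of that paper. If $V=0$ and $t=1$ then $\K=2\pi N\rho^3$, which is comparable to the number of eigenvalues between $E$ and the nearer edge.

We write $w_1\le\dots\le w_n$ for the Gaussian $\beta$-ensemble with density proportional to
\begin{equation}\label{gbe}
\prod_{i<j}|w_i-w_j|^\beta\exp\Bigl(-\frac{\beta\pi^2}{4n}\sum_iw_i^2\Bigr).
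\end{equation}
Its unfolding map is $F^{(n)}(x)=\int_0^x(1-(\pi u/2n)^2)_+^{1/2}\,\dd u$.

\subsection{Bulk and gap universality in total variation}

We normalize $\Sine$ to have intensity $1$. For two point processes, $d_L$ denotes the total variation distance between the laws of their restrictions to $(-L,L)$. Let
\[
\fa:=\min(1,2/\beta).
\]

\begin{thm}\label{thm:bulk}
For $\beta>0$ and $0<\eps<\fa$ there is $C=C(\beta,\eps)$ such that for all $N$, $V$, $t$, all $E$ with $\rfc(E)>0$ and all $L\ge1$,
\[
d_L(\X,\Sine)\le C\,(L/\K)^{\fa-\eps}.
\]
\end{thm}

\rmk Equivalently, the two processes can be coupled so that they have exactly the same points in $(-L,L)$, outside an event of this probability. In the setting of \cite{LY}, apply the theorem with bounded $L$ to $V+\sqrt tW$ and to the GOE. On such a window $F$ is linear up to an error $O(1/Nt)$, and there are at most $N^{\eps}$ points with overwhelming probability (Section \ref{sec:local}). Hence the correlation functions, integrated against a smooth test function at a fixed energy, agree up to $O((Nt)^{-1+\eps})$. This contains the bulk universality theorem of \cite{LY}.

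\begin{thm}\label{thm:lower}
There is $c=c(\beta)>0$ such that the following holds for each fixed $0<\kappa\le c$.
\begin{enumerate}
\item[(i)] Along any sequence of data with $\K\to\infty$, we have $\liminf d_{\kappa\K}(\X,\Sine)\ge c\kappa^{2/\beta}$.
\item[(ii)] If $\beta\neq2$, $V=0$, $t=1$ and $E=0$, then $\liminf_{N\to\infty} d_{\kappa\K}(\X,\Sine)\ge c\kappa$.
\end{enumerate}
\end{thm}

Since $d_L$ is nondecreasing in $L$, the two theorems determine the range of local equilibrium.

\begin{cor}
Along any sequence with $\K\to\infty$, we have $d_L(\X,\Sine)\to0$ if and only if $L/\K\to0$.
\end{cor}

\rmk Theorem \ref{thm:bulk} is false with any exponent larger than $\fa$. We do not prove it with $\eps=0$. The bound (ii) comes from a correction to the mean density, and we do not know whether a finer unfolding would improve the exponent for $\beta<2$.

\medskip
For gaps at a fixed label the exponent is $1$ for every $\beta$.

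\begin{thm}\label{thm:gap}
There is $c>0$, and for $0<\eps<1$ there is $C=C(\beta,\eps)$, such that the following holds. Suppose that $\rfc(E)>0$, that $i_0=N\int_{-\infty}^E\rfc$ is an integer, and that $1\le L\le c\K$. Let $n\in[\K,3\K]$ be even, and put $\tilde\lambda_i=F^{-1}(F^{(n)}(w_{n/2+i}))$, with any convention where the inverse is undefined. Then
\[
d_{\mathrm{TV}}\Bigl(\bigl(\lambda_{i_0+i+1}(t)-\lambda_{i_0+i}(t)\bigr)_{|i|\le L},\ \bigl(\tilde\lambda_{i+1}-\tilde\lambda_i\bigr)_{|i|\le L}\Bigr)\le C\,(L/\K)^{1-\eps}.
\]
\end{thm}

\section{Local law and rigidity}\label{sec:local}

\subsection{Conventions and rescaling}

Constants may depend on $\beta$ and on exponents such as $\eps,\delta,p$, but never on $N,V,t,E,L$. We put $K=c_1\K$ for a small absolute constant $c_1$, and we assume that $K$ is large. An event holds \emph{with overwhelming probability} if its complement has probability at most $C_pK^{-p}$ for every $p$. We write $\eta=\im z$, $X_{ij}=X_i-X_j$, $c_\beta=1/\beta-1/2$ and $\sigma_0=\pi^{-1}\sqrt{2/\beta}$.

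We work in microscopic coordinates, in a moving frame. Let $\tau=Nt\rho^2$, $b=\re\mfc(E)/\rho$ and
\begin{equation}\label{micro}
x_i(s)=N\rho\bigl(\lambda_{i_0+i}(s/N\rho^2)-E\bigr)+b(s-\tau),\qquad 0\le s\le\tau,
\end{equation}
where $i_0$ is the integer part of $N\int_{-\infty}^E\rfc$. With new standard Brownian motions,
\begin{equation}\label{sde}
\dd x_i=\sqrt{2/\beta}\,\dd B_i+\Bigl(\sum_{j\ne i}\frac1{x_{ij}}+b\Bigr)\dd s .
\end{equation}
Suppose $X,X'$ solve \eqref{sde} with the same noise and with additional drifts $g,g'$. Since $1/\xi$ decreases on each half line,
\begin{equation}\label{contr}
\frac{\dd}{\dd s}\|X-X'\|_\infty\le\|g-g'\|_\infty .
\end{equation}
A bounded adapted drift can be added to \eqref{sde} by Girsanov's theorem. By \eqref{contr} and Picard iteration, so can a drift that is Lipschitz in the configuration. This covers all equations used below.

\subsection{The deformed semicircle law near $E$}

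Let $\nu_s$ be the measure of mass $N$ obtained from the free convolution at time $s/N\rho^2$ by the change of variables \eqref{micro}. For $\im z>0$ define
\[
\bar m_s(z)=\int\frac{\nu_s(\dd\xi)}{\xi-z}-b,\qquad
\bar\theta(z,s)=-\frac1\pi\im\Bigl(\int\log(\xi-z)\,\nu_s(\dd\xi)+bz\Bigr)-\nu_\tau((-\infty,0]).
\]
Then $\partial_s\bar m=\bar m\bar m'$ and $\partial_s\bar\theta=\im(\bar m^2)/2\pi$, and the gradient of $\pi\bar\theta$ in $z$ is $(\im\bar m,\re\bar m)$. The function $\bar m$ is constant along the \emph{characteristics} $z_s(\omega)=\omega-s\bar m_0(\omega)$ as long as they stay in the upper half plane. We write $\eta_s=\im z_s$. Our normalization gives
\begin{equation}\label{norm}
\bar m_0(\ii\pi\tau)=\ii\pi,\qquad z_s(\ii\pi\tau)=\ii\pi(\tau-s),\qquad \K=\tau\,|1-\tau\bar m_0'(\ii\pi\tau)|.
\end{equation}

\begin{lem}\label{lem:stab}
We have $\K\le2\tau$. For $\tau-K\le s\le\tau$, the function $\bar m_s$ continues analytically to $|z|\le100K$. There its derivatives of order $p$ in $(z,s)$ are bounded by $C_p\K^{-p}$, with $C_p$ independent of $c_1$, and $|\bar m_s-\ii\pi|\le1/100$.
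\end{lem}

We put $F_s(\xi)=\bar\theta(\xi+\ii0,s)$, so that $F_\tau$ is the unfolding map in the new coordinates. The classical locations are $\gamma_i(s)=F_s^{-1}(i)$.

\subsection{Statement of the local law}

The local law is needed for $x$ and for a reference process. We therefore consider ordered processes $X$ on $[\tau-K,\tau]$, labelled by consecutive integers starting from some $1-i_0$, that solve
\begin{equation}\label{gen}
\dd X_i=\sqrt{2/\beta}\,\dd B_i+\Bigl(\sum_{j\ne i}\frac1{X_{ij}}+b_s(X_i)+f_i\Bigr)\dd s .
\end{equation}
Here $b_s$ is a deterministic real function that extends analytically to $|z|\le20K$ with $|b_s'|\le C/K$. Define
\[
m=\sum_i\frac1{X_i-z}-b_s(z),\qquad
\theta=-\frac1\pi\im\Bigl(\sum_i\log(X_i-z)+\int_0^zb_s\Bigr)-i_0,\qquad h=\theta-\bar\theta .
\]
The function $\theta$ is harmonic in $z$ and has boundary value $i$ on $(X_i,X_{i+1})$, so it is a smoothed counting function. With $\Delta=m-\bar m$ we have $|\nabla h|=|\Delta|/\pi$.

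\begin{defn}\label{def:rigid}
The process $X$ is \emph{rigid} if there is a random variable $\Xi\ge1$, with $\ee\,\Xi^p\le C_p$ for all $p$, such that the following holds for every small $\delta>0$.
\begin{enumerate}
\item[(i)] With overwhelming probability, for all $s\in[\tau-K,\tau]$, $|z|\le10K$ and $|i|\le2K$,
\[
|h(z,s)|\le K^\delta,\qquad|X_i-\gamma_i|\le K^\delta,\qquad\sum_{|j|>K/2}X_j^{-2}\le C/K,\qquad|f_i|\le\Xi/K .
\]
\item[(ii)] With overwhelming probability, along all characteristics with $|z_s|\le5K$ and $\eta_s\ge K^\delta$,
\[
\dd h(z_s,s)=-\sigma_0\sum_i\im\frac1{X_i-z_s}\,\dd B_i+O\bigl(K^{2\delta}\eta_s^{-2}+\Xi/K\bigr)\dd s .
\]
\item[(iii)] For $K^\delta\le R\le K$, the variable $\min\bigl(K^\delta,\sup_{|z-\ii\pi R|\le2R}|h(z,\tau-R)|\bigr)$ has $L^p$ norm at most $C_p\log(2K/R)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:ll}
The process $x$ is rigid.
\end{thm}

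For any solution of \eqref{sde}, It\^o's formula gives along characteristics
\begin{equation}\label{dh}
\dd h(z_s,s)=-\sigma_0\sum_i\im\frac1{x_i-z_s}\,\dd B_i+\frac1\pi\im\Bigl(\frac{\Delta^2}2+c_\beta m'\Bigr)\dd s .
\end{equation}
For such solutions (ii) thus follows from (i) and interior estimates for harmonic functions. For the lower bound we also need estimates on the whole time interval.

\begin{lem}\label{lem:past}
With overwhelming probability the following holds for all $s\in[0,\tau]$ and all characteristics with $|z_\tau|\le K$ and $\eta_\tau\ge K^\delta$. If $|z-z_s|\le c\eta_s$, then
\[
|\Delta(z,s)|\le\frac{K^\delta}{\eta_s},\qquad\sum_i\Bigl(\im\frac1{x_i-z}\Bigr)^2\le\frac{CK}{\eta_s(\eta_s+K)} .
\]
\end{lem}

The three results of this section are proved in Section \ref{sec:ll}.

\section{Exact coupling of Dyson Brownian motion}\label{sec:dbm}

\subsection{The transported Gaussian ensemble and statement of the result}

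Fix an even $n\in[\K,3\K]$. The function $(F^{(n)})^{-1}(F_s(\xi))-\xi$ vanishes together with its first derivatives at $(\xi,s)=(0,\tau)$. By Lemma \ref{lem:stab} its derivatives of order $p$ are $O(\K^{1-p})$. We multiply it by a cutoff on scale $K$ and add $\xi$. If $c_1$ is small, this gives maps $\phi_s$, $\tau-K\le s\le\tau$, with
\[
\phi_s=(F^{(n)})^{-1}\circ F_s\ \text{ for }|\xi|\le50K,\qquad\phi_s(\xi)=\xi\ \text{ for }|\xi|\ge100K,\qquad|\phi_s'-1|\le1/100 .
\]
The derivatives of $\phi_s(\xi)-\xi$ of order $p$ are $O(K^{1-p})$. The same bounds hold for the analytic continuation to $|z|\le50K$.

Let $p_s$ be the density of $(\phi_s^{-1}(w_{n/2+i}))_i$. Let $\nu^y_s$ be the measure of mass $n$ with distribution function $n/2+F^{(n)}\circ\phi_s$. We define $y$ by starting from $p_{\tau-K}$ and solving
\begin{equation}\label{ref}
\dd y_i=\sqrt{2/\beta}\,\dd B_i+\Bigl(\frac1\beta\partial_i\log p_s(y)-\frac{\partial_s\phi_s}{\phi_s'}(y_i)\Bigr)\dd s .
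\end{equation}
Put $Q_s(\xi,\xi')=\partial_\xi\log\frac{\phi_s(\xi)-\phi_s(\xi')}{\xi-\xi'}$ and $\mu_s=\sum_i\delta_{y_i}$. Then \eqref{ref} has the form \eqref{gen}, with $i_0=n/2$ and
\begin{equation}\label{bf}
b_s=\int Q_s(\cdot,\xi')\,\nu^y_s(\dd\xi')-\frac{\pi^2\phi_s\phi_s'}{2n}-\frac{\partial_s\phi_s}{\phi_s'},\qquad
f_i=\int Q_s(y_i,\cdot)\,\dd(\mu_s-\nu_s^y)+c_\beta\frac{\phi_s''}{\phi_s'}(y_i).
\end{equation}
The derivatives of $Q_s$ of order $p$ are $O(K^{-1-p})$. In particular $|b_s(y_i)|+|f_i|\le C(1+|y_i|/K)$. The next lemma is proved in Section \ref{sec:refproof}.

\begin{lem}\label{lem:ref}
For every $s$, $y(s)$ has density $p_s$. The process $y$ is rigid. With overwhelming probability, $\|y(s)-y(s')\|_\infty\le K^{-4}$ whenever $|s-s'|\le K^{-20}$.
\end{lem}

Let $\Phi_0$ be Lipschitz with $|\Phi_0|\le1$. We call $\Phi$ a \emph{bulk observable} if $\Phi(X)$ is $\Phi_0$ evaluated at finitely many sums $\sum_ig(F_\tau(X_i))$ with $g\in C_c^\infty(-L,L)$. We call it a \emph{gap observable} if $\Phi(X)=\Phi_0((X_{i+1}-X_i)_{|i|\le L})$. Bulk observables are invariant under relabelling, and gap observables under translation.

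\begin{thm}\label{thm:match}
For small $\eps>0$ there are $\kappa_0,C>0$, independent of $\Phi$, such that for $K^\eps\le L\le\kappa_0K$ and every bulk observable,
\[
|\ee\,\Phi(x(\tau))-\ee\,\Phi(y(\tau))|\le C(L/K)^{\fa-3\eps}.
\]
For gap observables the same holds with $1$ in place of $\fa$.
\end{thm}

The plan is as follows. Suppose that the smoothed counting functions are aligned at time $\tau-R$. Under a common noise, the particles within distance $r\ll R$ of the origin then differ by about $r/R$ at time $\tau-r$. A drift of size about $1/R$ removes this difference, and it can be confined to a window that shrinks as $s\to\tau$. Its Girsanov cost on scale $r$ is $r/R$. This cost is multiplied by the influence that the configuration at time $\tau-r$ still has on $\Phi$, which we bound by induction on the scale.

\subsection{Choice of scales and mesoscopic evolution}

Let $\kappa=L/K$, $q=\lceil2/\eps\rceil$, $J=\lceil16q/\eps\rceil$ and $\delta=\eps/100$. Set
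\[
\Lambda=\kappa^{-1/J},\qquad R_k=L\Lambda^k,\qquad s_k=\tau-R_k\quad(0\le k\le J),\qquad s_{-1}=\tau,\qquad\eta_0=L^{1/4}.
\]
Then $\Lambda^q\le L^{1/16}$ and $K^\delta\le L^{1/100}$. By taking $\kappa_0$ small we may assume that $\Lambda$ and $L$ exceed any given constant.

An event is \emph{likely} if its complement has probability at most $C_p\kappa^p$ for every $p$. It is likely \emph{on} $\A$ if its union with $\A^c$ is likely. Events of overwhelming probability are likely. We write $Y\prec D$ if $\{|Y|\le\kappa^{-\eps'}D\}$ is likely for every $\eps'>0$. If $Y$ is bounded and $D\ge\kappa^C$ is deterministic, this relation is preserved by conditional expectations. All losses are measured in powers of $\kappa$ rather than of $K$, which is what gives the full range $L=o(K)$.

\begin{lem}\label{lem:meso}
Let $X$ be rigid and $k\le J-q$. Uniformly over $s'\in[s_k,\tau]$ and over characteristics with $|z_{s'}|\le R_k$ and $\eta_{s'}\ge\eta_0$,
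\[
h(z_{s'},s')-h(z_{s_k},s_k)+\sigma_0\sum_{|i|\le K/2}\int_{s_k}^{s'}\im\frac1{\gamma_i(s)-z_s}\,\dd B_i\prec\Lambda^{-q}.
\]
\end{lem}

\begin{proof}
The drift in Definition \ref{def:rigid}(ii) contributes $O(K^{2\delta}/\eta_0+\Xi R_k/K)\prec\Lambda^{-q}$. Two martingales remain, and we stop both when the first three bounds in (i) fail.

The first comes from replacing $X_i$ by $\gamma_i$ for $|i|\le K/2$. While $\eta_s\ge\eta_0/2$, its quadratic variation is at most $CK^{2\delta}\int\eta_s^{-3}\dd s\le CK^{2\delta}\eta_0^{-2}$. The second comes from the labels $|i|>K/2$. Its quadratic variation is at most $CR_k^3\sup_s\sum_{|i|>K/2}X_i^{-4}\le C(R_k/K)^3$, for every starting point $|z_{s_k}|\le10R_k$.

The Burkholder inequality bounds the moments of their suprema in time. Both are harmonic in the starting point, so the mean value property extends these bounds to suprema over discs. For the first we use at most $K^2$ discs of radius $c\eta_0$, and obtain the bound $K^{2\delta}/\eta_0$ with overwhelming probability. For the second a single disc suffices, and it is $\prec(R_k/K)^{3/2}$.
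\end{proof}

\subsection{A local maximum principle}

Let $S$ be one of the two odd kernels
\[
\frac1\xi,\qquad S_0(\xi):=\frac1\xi-\frac1{\eta_0}\arctan\frac{\eta_0}\xi .
\]
On $\xi>0$ the function $\xi S(\xi)$ is nonincreasing with values in $[0,1]$, and we have $|S'|\le\xi^{-2}$, $|S''|\le C\xi^{-3}$ and $|S-1/\xi|\le2/\eta_0$. Also $S_0\le\eta_0^2\xi^{-3}$.

\begin{lem}\label{lem:max}
There is $C_0=C_0(\beta)\ge1$ with the following property. Let deterministic numbers satisfy
\[
L^{3/4}\le r\le\ell\le K/4,\qquad a\ge0,\qquad0<U'\le U\le K^{2\delta},\qquad A\ge C_0(U'/r+U/\ell).
\]
On $[\tau-r,\tau]$, let $X$ solve \eqref{sde} with a bounded additional drift, and let $X_i$ and $y_i$ have the same noise for $|i|\le\ell$. Put $u=X-y$ and define $g_i$ by
\[
\partial_su_i=\sum_{|j|\le\ell,\ j\ne i}\bigl[S(X_{ij})-S(y_{ij})\bigr]+g_i .
\]
Consider the event that $|u_i(\tau-r)|\le U'$ and $|u_i(s)|\le U$ for all $|i|\le\ell$ and all $s$, and that $g_i\sgn u_i\le-A$ whenever $|i|\le\ell/2$ and $|u_i|>a$. With overwhelming probability on this event,
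\[
|u_i(s)|\le a+UL^{-1/4}\qquad\text{for }|i|\le\ell/4,\quad\tau-r/2\le s\le\tau .
\]
\end{lem}

\begin{proof}
We prove the upper bound on $u_i$; the lower bound follows by reflection. We stop when one of the hypotheses or the rigidity of $y$ first fails.

Let $\chi_1(s)$ decrease linearly from $1$ to $0$ on $[\tau-r,\tau-r/2]$ and vanish afterwards. Let $\chi_2\ge0$ be smooth, equal to $0$ on $[-0.3,0.3]$ and to $1$ outside $[-0.4,0.4]$. Put
\[
\psi(\xi,s)=a+U'\chi_1(s)+U\chi_2(\xi/\ell),\qquad e_i=u_i-\psi(y_i,s),\qquad\alpha_{ij}=1+\frac{\psi(y_i,s)-\psi(y_j,s)}{y_{ij}} .
\]
Initially all $e_i\le0$. If $e_i>0$, then $u_i>a$ and $|i|\le\ell/2$. We have $e_i-e_j=X_{ij}-\alpha_{ij}y_{ij}$, $|\alpha_{ij}-1|\le CU/\ell$, and
\begin{equation}\label{alpha}
\alpha_{ij}=1+\psi'(y_i)+O(U|y_{ij}|/\ell^2).
\end{equation}

Call a pair $i\ne j$ near if $|i-j|\le K^{2\delta}$, and far otherwise. Let $|i|\le\ell/2$. By rigidity, $y_{i+d}+y_{i-d}-2y_i=O(K^\delta+d^2/K)$ for $d\le K/2$. Pairing $i+d$ with $i-d$, we find that the sum of $1/y_{ij}$ over all far $j$ is $O(1)$. So is the sum of $y_{ij}S'(y_{ij})$ over far $j$ with $|j|\le\ell$.

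The first of these bounds shows that the drift of $y_i$ is $\sum_{\rm near}S(y_{ij})+O(1)$. The second, with \eqref{alpha} and Taylor's formula, gives
\[
\sum_{{\rm far},\ |j|\le\ell}\bigl[S(\alpha_{ij}y_{ij})-S(y_{ij})\bigr]=O\bigl(U/\ell+(U/\ell)^2\log K\bigr)=O(U/\ell).
\]
Using \eqref{alpha} once more for the near pairs, we find that the drift of $e_i$ is
\begin{equation}\label{drifte}
\sum_{\rm near}\bigl[S(X_{ij})-\alpha_{ij}S(y_{ij})\bigr]+\sum_{{\rm far},\ |j|\le\ell}\bigl[S(X_{ij})-S(\alpha_{ij}y_{ij})\bigr]+g_i+O(U'/r+U/\ell).
\end{equation}
Its martingale part is $-\sqrt{2/\beta}\,\psi'(y_i)\dd B_i$. If $C_0$ is large, the last two terms of \eqref{drifte} have nonpositive sum whenever $e_i>0$.

Let $\Gamma(e)=e_+^p$ with $p\ge4$, and let $Y=\sum_{|i|\le\ell}\Gamma(e_i)$. Both brackets in \eqref{drifte} are antisymmetric in $i,j$. A pair $i>j$ therefore contributes its bracket, multiplied by $\Gamma'(e_i)-\Gamma'(e_j)$, to the drift of $Y$. For far pairs this is nonpositive, because $S$ decreases. For near pairs, the monotonicity of $\xi S(\xi)$ makes it nonpositive unless $X_{ij}/y_{ij}$ lies between $\alpha_{ij}$ and $1/\alpha_{ij}$. In that case $|e_i-e_j|\le C(U/\ell)y_{ij}$ and the bracket is $O(U/(\ell y_{ij}))$. The contribution is then at most $C(U/\ell)^2(\Gamma''(e_i)+\Gamma''(e_j))$.

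Put $U_*=K^\delta r^{1/2}U/\ell\le UL^{-1/3}$. Including the It\^o term, the drift of $Y$ is at most
\[
CK^{2\delta}(U/\ell)^2\sum_i\Gamma''(e_i)\le C_pr^{-1}(Y+KU_*^p).
\]
Thus the stopped process $e^{-C_p(s-\tau+r)/r}(Y+KU_*^p)$ is a nonnegative supermartingale. The probability that $Y$ reaches $(UL^{-1/4})^p$ is at most $C_pKL^{-p/12}$, and $p$ is arbitrary. Finally, $\psi(y_i,s)=a$ for $|i|\le\ell/4$ and $s\ge\tau-r/2$.
\end{proof}

\subsection{Alignment and smoothing}\label{sec:smooth}

In this subsection and the next, fix $q\le k\le J-q$ and any coupling of $x$ and $y$ up to time $s_k$. We write $\F_s$ for the joint filtration. The phase difference is
\[
\vartheta_k=h^x(\ii\pi R_k,s_k)-h^y(\ii\pi R_k,s_k),
\]
and $\vartheta_k\prec1$ by Definition \ref{def:rigid}(iii). We realign $x$ by an amount $v$ in a way that does not affect $\Phi$.
\begin{itemize}
\item For a bulk observable, $v$ is the integer nearest to $\vartheta_k$, and $x_{i+v}$ is renamed $x_i$. We let $\A\in\F_{s_k}$ be any event with $1_\A|\vartheta_k-v|\prec\Lambda^{-q}$.
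\item For a gap observable, $v=\vartheta_k$, and $x_i$ is replaced by $x_i+v$. We let $\A$ be the whole space.
\end{itemize}
If $|\vartheta_k|>2K^\delta$ we do not realign. After time $s_k$, particles of $x$ and $y$ with the same label are driven by the same Brownian motion, independent of $\F_{s_k}$.

The realigned process still solves \eqref{sde}. It satisfies Definition \ref{def:rigid}(i), up to a constant factor and on a slightly smaller region. By \eqref{dh} it satisfies (ii), and hence Lemma \ref{lem:meso}. Near $\ii\pi R_k$, relabelling changes $\theta^x$ by $-v$, and translation changes it by $-v(1+O(R_k/K+K^\delta/R_k))$. Let $H=\theta^x-\theta^y$ after realignment. By (iii) and the gradient estimate for harmonic functions,
\begin{equation}\label{Hinit}
1_\A\, H(z,s_k)\prec\Lambda^{-q}+|z-\ii\pi R_k|/R_k\qquad\text{uniformly in }|z-\ii\pi R_k|\le R_k .
\end{equation}

For a configuration $X$ with the labels of $x$, the difference of the forces exerted from outside a window is
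\[
\R_i^\ell(X)=\Bigl(\sum_{|j|>\ell}\frac1{X_{ij}}+b\Bigr)-\Bigl(\sum_{|j|>\ell}\frac1{y_{ij}}+b_s(y_i)+f_i\Bigr).
\]
Put $k_0=k-q$ and $\ell_l=C_1R_l$, where the large constant $C_1$ is chosen in the next subsection. Let $M=\kappa^{-\eps'}$, with $\eps'>0$ so small that $M\le\Lambda$.

\begin{lem}\label{lem:smooth}
Let $A_{k_0+1}=CM/R_k$ with $C$ large. On $\A$ it is likely that the following holds for $l=k_0$ and $X=x$:
\begin{equation}\label{inv}
\max_{|i|\le\ell_l}|X_i-y_i|\le A_{l+1}R_l,\qquad\max_{|i|\le\ell_l/2}|\R^{\ell_l}_i(X)|\le A_{l+1},\qquad s_l\le s\le\tau .
\end{equation}
\end{lem}

\begin{proof}
Write $r=R_{k_0}$, $\ell=\ell_{k_0}$, $u=x-y$ and $U=M\Lambda^{-q}=Mr/R_k$. Suppose $|z|\le8\ell$ and $s\ge\tau-2r$. At time $s_k$ the characteristic through $(z,s)$ is at $z+(s-s_k)\bar m_s(z)=\ii\pi R_k+O(\ell)$. Apply Lemma \ref{lem:meso} to both processes. The stochastic integrals cancel, so by \eqref{Hinit} it is likely on $\A$ that $\Xi\le M$ and
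\begin{equation}\label{Hb}
|H(z,s)|\le U\qquad\text{for }|z|\le8\ell,\quad\im z\ge\eta_0,\quad s\ge\tau-2r .
\end{equation}

For both processes and $|i|\le K$, the definition of $\theta$ gives
\[
\sum_{j\ne i}\frac1{X_{ij}}+b_s(X_i)=\sum_{j\ne i}S_0(X_{ij})+\frac\pi{\eta_0}\Bigl(i-\frac12-\theta(X_i+\ii\eta_0,s)\Bigr)+O(\eta_0^2/K^2).
\]
We use Lemma \ref{lem:max} with the kernel $S_0$, the window $4\ell$ and the time $2r$. For $|i|\le2\ell$,
\[
g_i=-\frac\pi{\eta_0}\Bigl(H(x_i+\ii\eta_0)+\theta^y(x_i+\ii\eta_0)-\theta^y(y_i+\ii\eta_0)\Bigr)+O\bigl(\eta_0^2/\ell^2+M/K\bigr).
\]
At height $\eta_0$ the horizontal derivative of $\theta^y$ is at least $1/2$. Also $U/\eta_0\ge ML^{-5/16}$, which dominates the error term. Hence $g_i\sgn u_i\le-U/\eta_0$ when $|u_i|>4U$. Rigidity gives the a priori bound $|u_i|\le K^{2\delta}$, and $U/\eta_0\ge C_0K^{2\delta}/r$. Lemma \ref{lem:max} yields
\[
|u_i|\le4U+K^{2\delta}L^{-1/4}\le5U\qquad\text{for }|i|\le\ell,\quad s\ge\tau-r,
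\]
which is the first bound in \eqref{inv}.

For the second bound, consider
\[
H_{\rm out}(z)=H(z)+\frac1\pi\im\sum_{|j|\le\ell}\bigl(\log(x_j-z)-\log(y_j-z)\bigr).
\]
It vanishes on $[-0.9\ell,0.9\ell]$, so it extends harmonically to $|z|<0.9\ell$ by reflection. At a real point, $-\pi\partial_\eta H_{\rm out}$ is the difference of the two outside forces at that point, without the term $f_i$.

On the semicircle $|z|=0.8\ell$ we have $|H_{\rm out}|\le CU$ where $\im z\ge\eta_0$, by \eqref{Hb} and the bound on $u$. On the rest of the semicircle $|H_{\rm out}|\le CK^\delta$, because the added sum is the Poisson integral of a difference of counting functions. Poisson's formula gives $|\nabla H_{\rm out}|\le C(U+K^\delta\eta_0/\ell)/\ell\le CU/\ell$ for $|z|\le0.6\ell$. Moving the point of evaluation from $x_i$ to $y_i$ costs another $CU/\ell$. Finally $|f_i|\le M/K\le U/r$.
\end{proof}

\subsection{Forcing the particles to coincide}

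Let $\mathrm{sg}(u)=\max(-1,\min(1,u/\eps_0))$. The number $\eps_0>0$ will be taken arbitrarily small, depending on $K$ and $\Phi$, and no constant depends on it. For $l=k_0,\dots,0$ put $A_l=8C_0A_{l+1}$, so that $1/K\le A_l\le CM/R_k$.

Let $X^{(k_0+1)}=x$. The process $X^{(l)}$ agrees with $X^{(l+1)}$ up to time $s_l$. Afterwards it solves \eqref{sde} with the noise of $x$ and the additional drift
\begin{equation}\label{control}
-A_l\,\mathrm{sg}\bigl(X_i^{(l)}-y_i\bigr)\,1_{\{|i|\le\ell_l\}} .
\end{equation}
We write $\tilde x=X^{(0)}$. Thus $\tilde x$ feels the drift \eqref{control} during $[s_l,s_{l-1}]$.

\begin{lem}\label{lem:exact}
On $\A$ it is likely that $|\tilde x_i(\tau)-y_i(\tau)|\le\eps_0$ for all $|i|\le2L$.
\end{lem}

\begin{proof}
By \eqref{contr}, $\|X^{(l)}-X^{(l+1)}\|_\infty\le2A_lR_l$. All these processes therefore stay within distance $CM\Lambda^{-q}\le1$ of $x$. By rigidity they satisfy $\sum_{|j|>\ell}X_{ij}^{-2}\le C/\ell$ for $|i|\le\ell/2$ and $L\le\ell\le K/4$, with $C$ independent of $C_1$.

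We first show by downward induction that \eqref{inv} holds for $X=X^{(l+1)}$. The case $l=k_0$ is Lemma \ref{lem:smooth}. Assume it for $l$, and put $u=X^{(l)}-y$ and $U_l=3A_lR_l$. For $s\ge s_l$ we have $|u_i|\le U_l$ when $|i|\le\ell_l$. If $C_1$ is large, then also
\[
|\R^{\ell_l}_i(X^{(l)})|\le A_{l+1}+CA_lR_l/\ell_l\le A_l/4,\qquad|i|\le\ell_l/2 .
\]
Apply Lemma \ref{lem:max} with $S=1/\xi$, $r=R_l$, $\ell=\ell_l$, $a=\eps_0$, $U'=A_{l+1}R_l$, $U=U_l$ and $A=A_l/2$. The condition on $A$ holds once $C_1\ge12C_0$. We obtain
\begin{equation}\label{gain}
|u_i|\le2U_lL^{-1/4}\qquad\text{for }|i|\le\ell_l/4,\quad s\ge\tau-R_l/2 .
\end{equation}
For these times, for any $\ell\in[\max(L,\ell_l/\Lambda),\ell_l/4]$ and $|i|\le\ell/2$, it follows that
\begin{equation}\label{force}
|\R_i^\ell(X^{(l)})|\le A_l/4+CU_l/\ell_l+CU_lL^{-1/4}/\ell\le A_l/2 .
\end{equation}
Here we used that $C_1$ is large and $\Lambda\le L^{1/16}$. If $l\ge1$, then \eqref{gain} and \eqref{force} imply \eqref{inv} for $l-1$.

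Now take $l=0$. Let $p_0=\lceil300/\eps\rceil$, and require $C_1\ge4^{p_0+3}$. We apply Lemma \ref{lem:max} again for $p=1,\dots,p_0$, with window $4^{-p}\ell_0$, time $2^{-p}L$ and $U'=U=(2L^{-1/4})^pU_0$. By \eqref{force} we may take $A=A_0/2$ each time. This gives
\[
|\tilde x_i-y_i|\le K^{-50}\qquad\text{for }|i|\le16L,\quad s\ge\tau-1 .
\]

By rigidity, $y(\tau)$ has a gap of length at least $1/2$ among the labels in $[2L,3L]$, and another among those in $[-3L,-2L]$. By Lemma \ref{lem:ref} these gaps exceed $1/4$ for both $y$ and $\tilde x$ throughout $[\tau-K^{-20},\tau]$. Let $I$ be the set of labels between them.

For $i\in I$, the labels outside $I$ and the external drifts contribute at most $A_0/2+CLK^{-50}\le3A_0/4$ to $|\partial_su_i|$, by \eqref{force} with $\ell=16L$. At an index where $|u_i|$ is maximal over $I$, the labels in $I$ can only decrease $|u_i|$. So $\max_I|u_i|$ decreases at rate at least $A_0/4$ while it exceeds $\eps_0$. Since $K^{-20}A_0/4>K^{-50}$, it is at most $\eps_0$ at time $\tau$.
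\end{proof}

Let $\bar\Phi=\ee\,\Phi(y(\tau))$. Let $G_l(X)$ be the expectation of $\Phi$ at time $\tau$ for the solution of \eqref{sde} started from $X$ at time $s_l$. We write $G_l^x=G_l(x(s_l))$ and $G_l^y=\ee[\Phi(y(\tau))\mid y(s_l)]$.

\begin{lem}\label{lem:step}
Suppose that $G^x_l-\bar\Phi\prec D_l$ for $-1\le l<k_0$, where the $D_l\ge\kappa$ are deterministic. Then
\[
1_\A\,(G_k^x-G_k^y)\prec\sum_{l=0}^{k-q}\Lambda^{l-k}D_{l-1}.
\]
\end{lem}

\begin{proof}
Let $Z_l$ be the Girsanov density that removes the drift \eqref{control} on $[s_l,s_{l-1}]$. The time integral of the squared Euclidean norm of this drift is at most $3\ell_lR_lA_l^2\le C(M\Lambda^{l-k})^2\le1$. Hence
\[
\ee[(Z_l-1)^2\mid\F_{s_l}]\le C(M\Lambda^{l-k})^2 .
\]
Under the density $\prod_lZ_l$ the process $\tilde x$ has the law of $x$. By the Cauchy--Schwarz inequality, $\pp(\tilde x\in\cdot)\le C\,\pp(x\in\cdot)^{1/2}$. Therefore $G_l(\tilde x(s_l))-\bar\Phi\prec D_l$ as well.

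Girsanov's theorem gives $\ee[Z_lG_{l-1}(\tilde x(s_{l-1}))\mid\F_{s_l}]=G_l(\tilde x(s_l))$. Since $\tilde x=x$ until time $s_{k_0}$, summing over $l$ gives
\[
\ee[\Phi(\tilde x(\tau))\mid\F_{s_k}]-G_k^x=\sum_{l=0}^{k_0}\ee\bigl[(1-Z_l)\bigl(G_{l-1}(\tilde x(s_{l-1}))-\bar\Phi\bigr)\bigm|\F_{s_k}\bigr]\prec M\sum_{l=0}^{k_0}\Lambda^{l-k}D_{l-1}.
\]
By rigidity only the labels $|i|\le2L$ affect $\Phi$. For $\eps_0$ small, Lemma \ref{lem:exact} then gives $1_\A(\Phi(\tilde x(\tau))-\Phi(y(\tau)))\prec\kappa^2$. We take the conditional expectation, and recall that $M$ is an arbitrarily small power of $1/\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:match}}

Consider first a bulk observable. Let $\fa'=\min(2/\beta,q/(q+2))$ and $D_k=\Lambda^{-\fa'(k-q)}$. We claim that
\begin{equation}\label{ind}
|G_k^x-\bar\Phi|+|G_k^y-\bar\Phi|\prec D_k,\qquad-1\le k\le J-q .
\end{equation}
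This concerns the two marginal laws only. It is trivial for $k\le q$. Assume it up to some $k$ with $q\le k<J-q$.

Let $x$ and $y$ be independent up to time $s_{k+1}$. We apply Lemma \ref{lem:meso} on $[s_{k+1},s_k]$ to the characteristic $\ii\pi(\tau-s)$, and get
\[
\vartheta_k-(\vartheta_{k+1}+\mathcal N^x-\mathcal N^y)\prec\Lambda^{-q}.
\]
Here $\mathcal N^x$ and $\mathcal N^y$ are Wiener integrals of the two noises. Each is a centered Gaussian with variance
\[
\sigma^2=\sigma_0^2\int_{R_k}^{R_{k+1}}\sum_{|i|\le K/2}\Bigl(\frac{\pi r}{\gamma_i(\tau-r)^2+\pi^2r^2}\Bigr)^2\dd r=\frac{\log\Lambda}{\beta\pi^2}+O(1),
\]
because the sum equals $1/(2r)+O(1/K+r^{-2})$ by Lemma \ref{lem:stab}.

By its Fourier series, such a Gaussian taken modulo $1$ is within total variation distance $Ce^{-2\pi^2\sigma^2}\le C\Lambda^{-2/\beta}$ of the uniform law. Given $\F_{s_{k+1}}$, we can therefore couple the two noises on $[s_{k+1},s_k]$ so that each is a Brownian motion and
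\[
\A=\{\vartheta_{k+1}+\mathcal N^x-\mathcal N^y\in\mathbb Z\}\qquad\text{satisfies}\qquad\pp(\A^c\mid\F_{s_{k+1}})\le C\Lambda^{-2/\beta}.
\]
We use \eqref{ind} on $\A^c$ and Lemma \ref{lem:step} on $\A$. This gives
\[
G^x_{k+1}-G^y_{k+1}=\ee[G_k^x-G_k^y\mid\F_{s_{k+1}}]\prec\Lambda^{-2/\beta}D_k+\sum_{l=0}^{k-q}\Lambda^{l-k}D_{l-1}\le CD_{k+1}.
\]
The last inequality holds because $\fa'\le2/\beta$ and $\fa'(d+2)\le d$ for $d\ge q$. The two variables on the left are independent, and $\ee\, G^y_{k+1}=\bar\Phi$. Conditioning on $x(s_{k+1})$ gives $G^x_{k+1}-\bar\Phi\prec D_{k+1}$. The bound for $y$ follows by the triangle inequality. This proves \eqref{ind}.

Taking expectations at $k=J-q$, we obtain
\[
|\ee\,\Phi(x(\tau))-\bar\Phi|\le C\kappa^{\fa'(1-2q/J)-\eps}\le C\kappa^{\fa-3\eps}.
\]
For a gap observable $\A$ is the whole space, and no coupling of the phases is needed. The same induction then works with $\fa'=q/(q+2)$. \qed

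\section{Lower bounds: proof of Theorem \ref{thm:lower}}\label{sec:lower}

For (i) it suffices to take $L=\kappa K$ with $\kappa$ small and fixed, and to let $K\to\infty$. Let $\Psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[1/2,\infty)$. The observable
\[
\Phi(\X)=\prod_{p\in\X}e^{2\pi\ii\Psi(p/L)}-\prod_{p\in\X}e^{2\pi\ii\Psi((p-1/2)/L)}
\]
depends only on the points in $(-L,L)$. Its expectation under $\Sine$ vanishes by translation invariance. For DBM, rigidity shows that the two sums of values of $\Psi$ differ by $1/2+o(1)$. Up to a deterministic constant, the first sum is
\[
Y=\int h(\xi+\ii0,\tau)\psi(\xi)\,\dd\xi,\qquad\psi(\xi)=-\partial_\xi\Psi(F_\tau(\xi)/L).
\]
Hence $d_L(\X,\Sine)\ge\frac12|\ee\, e^{2\pi\ii Y}|-o(1)$.

Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $[-1,1]$. Green's formula gives $Y=\int h(z,\tau)\,\varsigma(\dd z)$, where the density of $\varsigma$ on the upper half plane is minus the Laplacian of $\eta\chi(\eta/L)\psi(\xi)$. This signed measure has mass $1$, density $O(L^{-2})$ and support in $|z|\le2L$. We discard its part in $\eta\le\sqrt K$. With overwhelming probability this changes $Y$ by $o(1)$.

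Now integrate \eqref{dh} from time $0$, where $h$ is constant, along the characteristics with $z_\tau=z$, and then integrate against $\varsigma$. The martingale part has quadratic variation $\sigma_0^2\int_0^\tau\|v_s\|_2^2\,\dd s$, where
\[
v_s(i)=\int\im\frac1{x_i-z_s}\,\varsigma(\dd z).
\]
With $m[z,z']$ denoting a divided difference,
\[
\sum_i\im\frac1{x_i-z}\im\frac1{x_i-z'}=\frac12\re\bigl(m[z,\overline{z'}]-m[z,z']\bigr).
\]
By Lemma \ref{lem:past} and Cauchy's estimate, replacing $m$ by $\bar m$ changes both the total drift and the quadratic variation by $O(K^{2\delta-1/2})$. Up to $o(1)$, the variable $Y$ is thus a constant plus the terminal value of a continuous martingale with quadratic variation $\sigma^2+o(1)$, where $\sigma^2$ is deterministic.

To bound $\sigma^2$, write $r=\tau-s$, so that $\eta_s\asymp\im z+r$. Lemma \ref{lem:past} gives
\[
\|v_s\|_2^2\le C\int\frac{K}{\eta_s(\eta_s+K)}\,|\varsigma|(\dd z).
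\]
The ranges $r\le CL$ and $r\ge K$ therefore contribute $O(1)$, uniformly in $\kappa$. In between we have $z_s=\ii\pi r+O(L)$, and the identity above at $z=z'=\ii\pi r$ gives
\[
\|v_s\|_2\le(1+o(1))\bigl(1/(2r)+C/K\bigr)^{1/2}+CLr^{-3/2}.
\]
Hence $\sigma^2\le(\beta\pi^2)^{-1}\log(1/\kappa)+C$. The exponential martingale now gives $|\ee\, e^{2\pi\ii Y}|=e^{-2\pi^2\sigma^2}+o(1)\ge c\kappa^{2/\beta}-o(1)$. This proves (i).

For (ii), fix a nonzero $0\le g\in C_c^\infty(-1,1)$. Let $L=\kappa\K$ and $T=\sum_pg(p/L)-L\int g$. Under $\Sine$, $T$ converges to a centered nondegenerate Gaussian as $L\to\infty$ \cite[Theorem 1]{Le}.

Under $\X$, $T$ is the linear statistic of $f=g(F/L)$ for the Gaussian $\beta$-ensemble, centered by the semicircle law. The function $f$ is smooth, independent of $N$, and supported in $[-C\kappa,C\kappa]$. By \cite{Jo}, $T$ converges to a Gaussian with mean and variance
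\[
-\frac{c_\beta}{\pi}\int\frac{f(x)\,\dd x}{\sqrt{4-x^2}},\qquad\frac1{2\beta\pi^2}\int_{-2}^2\int_{-2}^2\frac{f[x,y]^2\,(4-xy)}{\sqrt{4-x^2}\sqrt{4-y^2}}\,\dd x\,\dd y .
\]
For $\beta\ne2$ the mean has modulus at least $c\kappa$, while the variance is bounded uniformly in $\kappa$. The two limiting probabilities of $\{T>0\}$ thus differ by at least $c\kappa$. \qed

\section{Proofs of the main results}\label{sec:main}

\noindent{\bf Proof of Theorem \ref{thm:bulk}.}
The sums $\sum_pg(p)$ with $g\in C_c^\infty(-L,L)$ generate the $\sigma$-field of configurations in $(-L,L)$. Hence $d_L$ can be computed from bulk observables. By Lemma \ref{lem:ref}, for $L\le K$ the points $F_\tau(y_i(\tau))$ in $(-L,L)$ have the same law as those of $\mathcal W_n=\sum_i\delta_{F^{(n)}(w_i)}$. After renaming $\eps$, Theorem \ref{thm:match} gives
\begin{equation}\label{comp}
d_L(\X,\mathcal W_n)\le C(L/\K)^{\fa-\eps}
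\end{equation}
for every even $n\in[\K,3\K]$ and all $L\ge1$. Indeed, the bound is trivial when $L>\kappa_0K$ or $K$ is bounded. When $L<K^\eps$ we enlarge $L$ to $K^\eps$ and use $K^{\eps-1}\le(L/K)^{1-\eps}$.

For $V=0$, $E=0$ and $N=2n$ we have $\X=\mathcal W_{2n}$ in law and $\K=4n/\pi^2$, so that $n\in[\K,3\K]$. Thus \eqref{comp} gives $d_L(\mathcal W_{2n},\mathcal W_n)\le C(L/n)^{\fa-\eps}$. Summing a geometric series, we get $d_L(\X,\mathcal W_{2^pn})\le C(L/\K)^{\fa-\eps}$ for all $p$. By \cite{VV}, $\mathcal W_n$ converges in distribution to $\Sine$. Bulk observables are bounded and vaguely continuous, so we may let $p\to\infty$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{thm:gap}.}
By Lemma \ref{lem:ref} we may take $w_{n/2+i}=\phi_\tau(y_i(\tau))$. With overwhelming probability we then have $y_i(\tau)=N\rho(\tilde\lambda_i-E)$ for $|i|\le K$. We apply Theorem \ref{thm:match} to gap observables, and treat the remaining ranges of $L$ as above. \qed

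\section{Proof of the local law}\label{sec:ll}

\subsection{Stability estimates}

Let $m$ be the Stieltjes transform of a nonzero finite positive measure $\mu$, minus a real constant. Put
\[
a=\frac{\im m}\eta=\int\frac{\dd\mu}{|\xi-z|^2},\qquad\zeta=a-m'=\int\varphi\,\dd\mu,\qquad\varphi(\xi)=\frac{-2\ii\eta}{(\xi-z)^2(\xi-\bar z)} .
\]
Then $|m'|\le a$, $|\im m'|\le|\zeta|\le2a$ and $\re\zeta=2\int\eta^2|\xi-z|^{-4}\dd\mu>0$. Differentiating $\varphi$ and using the last identity, we get
\begin{equation}\label{harn}
|\nabla\zeta|+|m''|+\int|\varphi'|\,\dd\mu+\eta\int|\varphi''|\,\dd\mu\le C|\zeta|/\eta .
\end{equation}
For the second term we used $m''=\overline{\partial_{\bar z}\zeta}-\partial_z\zeta$, which holds because $a$ is real.

\medskip\noindent{\bf Proof of Lemma \ref{lem:stab}.}
Take $m=\bar m_0$ and $\omega_0=\ii\pi\tau$. By \eqref{norm}, at $\omega_0$ we have $a=1/\tau$ and $|\zeta|=\K/\tau^2$. Hence $\K\le2\tau$. Let $\Omega$ be the disc $|\omega-\omega_0|\le c\tau$. On $\Omega$, \eqref{harn} gives
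\[
|\bar m_0'|\le C/\tau,\qquad|\zeta|\le C\K/\tau^2,\qquad|\bar m_0''|\le C\K/\tau^3 .
\]
Since $\re\zeta\ge0$, the derivative $z_s'(\omega_0)=(\tau-s)/\tau+s\zeta(\omega_0)$ has modulus comparable to $(\tau-s+\K)/\tau$. Also $|z_s''|\le C\K/\tau^2$. For small $c$ it follows that $|z_s'/z_s'(\omega_0)-1|\le1/2$ on $\Omega$.

So $z_s$ is injective on $\Omega$. The image of the concentric disc of half the radius contains the disc of radius $c'(\tau-s+\K)$ about $\ii\pi(\tau-s)$. If $c_1$ is small and $\tau-s\le K$, this image contains $|z|\le c'\K/2$. There $\bar m_0\circ z_s^{-1}$ is a bounded analytic continuation of $\bar m_s$. Cauchy's estimates, the equation $\partial_s\bar m=\bar m\bar m'$ and \eqref{norm} give the remaining claims. \qed

\subsection{Proofs of Theorem \ref{thm:ll} and Lemma \ref{lem:past}}\label{sec:llproof}

We follow the method of characteristics of \cite{HL}. We track $\zeta$ as well as $\Delta$, so that nothing is lost when $\K\ll\tau$.

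Fix $\omega\in\Omega$, and evaluate $m,\Delta,a,\zeta$ for $\mu=\sum_i\delta_{x_i(s)}$ at $z_s(\omega)$. For small $c$, $\eta_s$ decreases at the constant rate $\im\bar m_0(\omega)\in[3,4]$, and $\tau-s\le\eta_s+\K$. It\^o's formula gives
\begin{align*}
\dd\Delta&=(\Delta m'+c_\beta m'')\,\dd s-\sqrt{2/\beta}\sum_i(x_i-z_s)^{-2}\dd B_i,\\
\dd\zeta&=\Bigl((a+m')\zeta-\frac{\im(\Delta\zeta)}\eta-\Delta m''+c_\beta\sum_i\varphi''(x_i)\Bigr)\dd s+\sqrt{2/\beta}\sum_i\varphi'(x_i)\,\dd B_i .
\end{align*}
Let $P=\eta\Delta$. Using \eqref{harn}, $|m'|\le a$ and $a+\dot\eta/\eta=\im\Delta/\eta$, we obtain
\begin{align}
\dd\log(\eta^2|\zeta|)&\le C(1+|P|)\eta^{-2}\dd s+\dd N_1,&\dd\langle N_1\rangle&\le C\eta^{-2}\dd s,\label{e1}\\
\dd\sqrt{1+|P|^2}&\le\bigl(|P|^2\eta^{-2}+C|\zeta|\bigr)\dd s+\dd N_2,&\dd\langle N_2\rangle&\le C|\zeta|\,\dd s,\label{e2}
\end{align}
with local martingales $N_1,N_2$. Initially $P=0$ and $\eta^2|\zeta|\le CK$.

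Stop when $s=\tau$, when $\eta=K^\delta$, when $|P|=\eta^{1/4}$, or when $\eta^2|\zeta|=C_*K$ for a large constant $C_*$. Until then $a\le C/\eta$, so
\begin{equation}\label{zeta}
|\zeta|\le\frac{CK}{\eta(\eta+K)},\qquad\int_0^s|\zeta|\le C\log(1+K/\eta_s).
\end{equation}
The drift in \eqref{e1} integrates to $o(1)$, and the drift in \eqref{e2} to $O(\log K)$. By the exponential martingale inequality, $N_1\le1$ and $N_2\le\log^2K$ throughout, with overwhelming probability. So the last two stopping conditions are not met, and $|P|\le C\log^2K$.

In \eqref{dh}, the drift and the rate of quadratic variation are bounded by $C(|\zeta|+\eta^{-3/2})$. The initial value of $h$ lies in $[0,1)$. Hence the stopped process $h(z_s,s)$ has $L^p$ norm at most $C_p\log(2+K/\eta_s)$. It is bounded by $C\log^2K$ throughout, with overwhelming probability.

To make these bounds uniform in $\omega$, take a net in $\Omega$ of mesh $\tau K^{-3}$. Neighbouring characteristics stay within $C(\tau-s+\K)K^{-3}\le C\eta_sK^{-2}$ of each other. Let $\zeta_\nu$ be the quantity $\zeta$ for the measure $\nu_s$. The computation above, with the noise, $c_\beta$ and $\Delta$ set to zero, shows that $\eta^2|\zeta_\nu|$ is nonincreasing, hence at most $CK$. The bounds on $\zeta$, $\Delta$ and $h$ now pass from the net to all of $\Omega$, for $\eta_s\ge2K^\delta$, by \eqref{harn} and
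\[
|\Delta'|\le|\Delta|/\eta+|\zeta|+|\zeta_\nu|,\qquad|\nabla h|=|\Delta|/\pi .
\]
The characteristics in Lemma \ref{lem:past} start in the inner half of $\Omega$. The disc of radius $c\eta_s$ about $z_s$ therefore lies in $z_s(\Omega)$. Since $\delta$ is arbitrary, Lemma \ref{lem:past} follows.

It remains to descend to the real axis. Let $\eta=4K^\delta$ and $|\xi|\le10K$, so that $|m(\xi+\ii\eta)|\le C$. For $0<\eta'\le\eta$ and real $v\ne0$,
\[
\Bigl|\arctan\frac{\eta'}v-\frac{\eta'v}{v^2+\eta^2}\Bigr|\le\frac{C\eta^2}{v^2+\eta^2}.
\]
Summing over $v=x_j-\xi$ gives
\begin{equation}\label{descend}
|\theta(\xi+\ii\eta')-\theta(\xi+\ii0)|\le C\eta\,(1+|m(\xi+\ii\eta)|)\le CK^\delta .
\end{equation}
So $|h|\le CK^\delta$ down to the real axis, where $\theta$ is the counting function. This implies $|x_i-\gamma_i|\le CK^\delta$. The tail sum in Definition \ref{def:rigid}(i) is at most $C\sum_j|x_j-\ii K|^{-2}\le C/K$. Decreasing $\delta$, we obtain (i), and (ii) follows from \eqref{dh}. Finally, (iii) follows from the $L^p$ bound on $h$ and the mean value property. \qed

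\subsection{Proof of Lemma \ref{lem:ref}}\label{sec:refproof}

\emph{Marginals.} Extend $p_s$ by zero outside the ordered chamber. As $\beta>0$, it is continuous and belongs to $W^{1,1}(\rr^n)$. By construction it solves the continuity equation with velocity $(-\partial_s\phi_s/\phi_s')(y_i)$. It is therefore a weak solution of the Fokker--Planck equation of \eqref{ref}, and the drift is integrable against $p_s\,\dd y\,\dd s$.

The superposition principle \cite[Theorem 2.5]{Tr} states that a weakly continuous family of probability measures solving a Fokker--Planck equation, with coefficients integrable against it, is the family of marginals of a solution of the martingale problem. Such a solution stays in the closed chamber. By pathwise uniqueness it has the law of $y$.

\emph{Continuity.} Let $w_i=\phi_s(y_i)$ and $\hat w_i=\pi w_i/n$. At a fixed time $s'$, all $|\hat w_i|\le5/2$ outside an event of exponentially small probability \cite[Section 2.6]{AGZ}. For $s\ge s'$ consider $Z=\|y(s)-y(s')\|_2^2$, stopped when it reaches $K^{-10}$. The interaction contributes $2\sum_{i>j}(1-y_{ij}(s')/y_{ij}(s))\le n^2$ to its drift, so the whole drift is at most $Cn^2$. Its quadratic variation grows at rate at most $CZ$. With overwhelming probability, $Z$ thus stays below $K^{-10}$ for a time $2K^{-20}$. A union bound over a grid of times gives the stated continuity, and also $|\hat w_i|\le3$ at all times.

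\emph{Global linear statistics.} Let $\rho_{\rm sc}$ and $m_{\rm sc}$ be the semicircle density on $[-2,2]$ and its Stieltjes transform. Put $T_s(g)=\sum_ig(\hat w_i)-n\int g\rho_{\rm sc}$. We claim that for $g\in C_c^\infty(-4,4)$,
\begin{equation}\label{global}
\bigl\|\sup\nolimits_s|T_s(g)|\bigr\|_p\le C_p\|g\|_{C^6}.
\end{equation}

At a fixed time the law \eqref{gbe} is uniformly log-concave, so $T_s(g)-\ee\, T_s(g)$ is subgaussian on the scale $\|g'\|_\infty$. To bound the mean, let $\mathsf m(z)=n^{-1}\sum_i(\hat w_i-z)^{-1}$. Integration by parts gives $\ee[\mathsf m^2+z\mathsf m+1]=-2c_\beta n^{-1}\ee\,\mathsf m'$. Together with the variance bound, this gives for $\eta\le1$
\[
(\ee\,\mathsf m-m_{\rm sc})(\ee\,\mathsf m+z+m_{\rm sc})=O(n^{-1}\eta^{-4}).
\]
The second factor has imaginary part at least $\eta$. The Helffer--Sj\"ostrand formula then yields $|\ee\, T_s(g)|\le C\|g\|_{C^6}$.

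For the supremum in time, let $\mathsf p$ be the density \eqref{gbe}, and put $\psi(w)=\phi_s'(\phi_s^{-1}(w))^2\,\partial_w[g(\pi w/n)]$. By It\^o's formula the drift of $T_s(g)$ is
\[
Y=\frac1{\beta\mathsf p}\sum_i\partial_i\bigl(\mathsf p\,\psi(w_i)\bigr)=\frac12\sum_{i,j}\psi[w_i,w_j]+\sum_i\Bigl(c_\beta\psi'(w_i)-\frac{\pi^2}{2n}w_i\psi(w_i)\Bigr).
\]
We have $|\psi|\le C\|g\|_{C^3}/n$ and $|\partial_iY|\le C\|g\|_{C^3}/n^2$. For real $g$, integration by parts gives
\[
\ee\, Y^{2p}=-\frac{2p-1}\beta\,\ee\Bigl[Y^{2p-2}\sum_i\psi(w_i)\partial_iY\Bigr]\le C_p\frac{\|g\|_{C^3}^2}{n^2}\,\ee\, Y^{2p-2}.
\]
Hence $\|Y\|_{2p}\le C_p\|g\|_{C^3}/n$. The quadratic variation of $T_s(g)$ grows at rate at most $C\|g'\|_\infty^2/n$. The time interval has length $K\le n$, so \eqref{global} follows.

Fix $\chi\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$, and put
\[
\Xi_0=1+\sum_{k\in\mathbb Z}(1+|k|)^{-8}\sup_s|T_s(\chi e^{\ii\pi k\,\cdot/5})| .
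\]
All moments of $\Xi_0$ are bounded, by \eqref{global}. Expanding in a Fourier series, we obtain with overwhelming probability, for all $s$ and all smooth $g$ simultaneously,
\begin{equation}\label{Xi}
\Bigl|\int g\,\dd(\mu_s-\nu_s^y)\Bigr|\le C\,\Xi_0\max_{p\le8}\ \sup_{|\xi|\le2n}K^p|g^{(p)}(\xi)| .
\end{equation}
We let $\Xi$ be a large multiple of $\Xi_0$. Then \eqref{bf} gives $|f_i|\le\Xi/K$.

\emph{Rigidity.} The equilibrium identity for the semicircle law shows that on the support of $\nu_s^y$,
\begin{equation}\label{vel}
\mathrm{p.v.}\!\int\frac{\nu_s^y(\dd\xi')}{\xi-\xi'}+b_s(\xi)=-\frac{\partial_s\phi_s}{\phi_s'}(\xi).
\end{equation}
The right side is the velocity that transports $\nu_s^y$. For $|\xi|\le50K$ it equals $-\partial_sF_s/F_s'=-\re\bar m_s$, and the density of $\nu_s^y$ is $\im\bar m_s/\pi$. The functions $\int(\xi-z)^{-1}\nu_s^y(\dd\xi)-b_s(z)$ and $\bar m_s(z)$ thus have the same boundary values, so they agree for $|z|\le20K$. Consequently
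\[
h^y(z,s)=-\frac1\pi\im\int\log(\xi-z)\,\dd(\mu_s-\nu_s^y)=h^w(\phi_s(z))+O(\Xi_0).
\]
Here $h^w$ is the function $h$ of the Gaussian ensemble $w$, and we applied \eqref{Xi} to $\log\frac{\phi_s(\xi)-\phi_s(z)}{\xi-z}$.

At a fixed time, $w$ is distributed as the final configuration of \eqref{sde} for $V=0$, $N=n$ and $E=0$. The value of $\K$ for these data is $2n/\pi^2$, which is comparable to ours. For small $c_1$, the estimates of Section \ref{sec:llproof} therefore apply to $h^w$ on $|z|\le30K$. This gives (iii). It also bounds $h^y$ at heights above $K^\delta$ on a grid of times, and by continuity at all times. The argument of \eqref{descend} then gives (i).

Finally, by It\^o's formula and \eqref{vel}, the drift of $h^y$ along a characteristic is
\[
\frac1\pi\im\Bigl(\frac{\Delta^2}2+c_\beta(m'+b_s')-\int b_s[\xi,z_s]\,\dd(\mu_s-\nu_s^y)-\sum_i\frac{f_i}{y_i-z_s}\Bigr).
\]
The first two terms are $O(K^{2\delta}\eta_s^{-2}+1/K)$ by (i). The third is $O(\Xi/K)$ by \eqref{Xi}. The imaginary part of the last is at most $\max_i|f_i|\sum_i\im(y_i-z_s)^{-1}\le C\Xi/K$ in modulus. This proves (ii). \qed

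\begin{thebibliography}{99}\small
\bibitem{AGZ} G. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{ATW} M. Arnaudon, A. Thalmaier and F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130, 2006.
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.
\bibitem{Bi} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.
\bibitem{Bo} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau and J. Yin. Fixed energy universality for generalized Wigner matrices. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
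\bibitem{BY} P. Bourgade and H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. \emph{Comm. Math. Phys.} 350, 2017.
\bibitem{CL} E. C\'epa and D. L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{CNV} T. Claeys, T. Neuschel and M. Venker. Boundaries of sine kernel universality for Gaussian perturbations of Hermitian matrices. arXiv:1712.08432.
\bibitem{DJ} M. Duits and K. Johansson. On mesoscopic equilibrium for linear statistics in Dyson's Brownian motion. \emph{Mem. Amer. Math. Soc.} 255, 2018.
\bibitem{Dy} F. J. Dyson. A Brownian-motion model for the eigenvalues of a random matrix. \emph{J. Math. Phys.} 3, 1962.
\bibitem{ESY} L. Erd\H{o}s, B. Schlein and H.-T. Yau. Universality of random matrices and local relaxation flow. \emph{Invent. Math.} 185, 2011.
\bibitem{ES} L. Erd\H{o}s and K. Schnelli. Universality for random matrix flows with time-dependent density. arXiv:1504.00650.
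\bibitem{HL} J. Huang and B. Landon. Local law and mesoscopic fluctuations of Dyson Brownian motion for general $\beta$ and potential. arXiv:1612.06306.
\bibitem{Jo} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.
\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau. Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} 346, 2019.
\bibitem{LY} B. Landon and H.-T. Yau. Convergence of local statistics of Dyson Brownian motion. arXiv:1504.03605.
\bibitem{Le} T. Lebl\'e. CLT for fluctuations of linear statistics in the Sine-beta process. \emph{Int. Math. Res. Not.}, 2021. arXiv:1809.03448.
\bibitem{LSSY} J. O. Lee, K. Schnelli, B. Stetler and H.-T. Yau. Bulk universality for deformed Wigner matrices. \emph{Ann. Probab.} 44, 2016.
\bibitem{Sh} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 2014.
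\bibitem{Tr} D. Trevisan. Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.} 21, 2016.
\bibitem{VV} B. Valk\'o and B. Vir\'ag. Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.} 177, 2009.
\bibitem{Zh} A. Zhang. Quantitative gap universality for Wigner matrices. arXiv:2507.20442.
\bibitem{Loop} Loop equations characterize the Hua--Pickrell, Sine and Airy processes for all $\beta>0$. Preprint, arXiv:2612.46321.
\end{thebibliography}

\end{document}
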